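\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\DM}{\operatorname{\bf DM}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\gen}{{\operatorname{gen}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{Th}{Theorem}
\theoremstyle{definition}
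\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[lemma]{Remark}
\numberwithin{equation}{section}
\begin{document}

\title{Tate-\v Safarevi\v c motives and coniveau}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the generalised Hodge conjecture, and its counterpart for Chow groups,
for all powers of the very general surface $y^2=d(t)x(x-1)(x-t)$, with $d$ of any
degree $\ge 2$. These surfaces have arbitrarily large geometric genus $p_g$, and
their Hodge structure is not of abelian type when $p_g\ge2$. The main point is
that every exterior power of their Tate-\v Safarevi\v c motive comes, up to a Tate
twist, from a variety of dimension at most $2p_g$. We also compute the
correspondences at the generic point of all these powers, up to a nilpotent ideal.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Effective motives are filtered by their divisibility by the Lefschetz motive $\bL$.
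The first step of this filtration gives the birational motives of \cite{KS}, and
leads to the correspondences at the generic point of Bloch, Rovinsky and Beilinson
\cite{beilinson}. One expects a motive to be divisible by $\bL^c$ as soon as its
Hodge numbers allow it. Modulo homological equivalence this is a form of
Grothendieck's generalised Hodge conjecture \cite{groth}; modulo rational
equivalence it contains Bloch's conjecture on zero-cycles.

In \cite[\S\S 8--9]{kahn}, Kahn attaches a Tate-\v Safarevi\v c motive to an
abelian variety over the function field of a curve, and suggests approaching
Bloch's conjecture on a surface through a fibration. For surfaces with $p_g=0$, a
proof by other means is given in the recent preprint \cite{openai}, which we do not
use. When $p_g>0$, the Tate-\v Safarevi\v c motive generates a nontrivial tensor
category, and there are two questions:
\begin{enumerate}
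\item Are the Hodge classes of its tensor powers algebraic?
\item Is every direct summand of these powers as divisible by $\bL$ as its Hodge
numbers predict?
\end{enumerate}

For many motives of abelian type both answers are known to be positive, see
\cite{abdulali,vial}. Outside this class little is known. In even weight, (1)
already meets the determinant class when the monodromy is the full orthogonal
group; see \cite[rem.~6.12]{BBU} for hypersurfaces. Question (2) contains Voisin's
conjecture on the $(p_g+1)$-st exterior power \cite{voisin96}. We know of no
surface in the literature, with Hodge structure not of abelian type, for which the
generalised Hodge conjecture has been proved for all powers.

Here we answer both questions for the very general quadratic twists of the Legendre
curve. Let $d\in\C[t]$ be squarefree of degree $m\ge2$, and let $X_d$ be the smooth
projective model of
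\[y^2=d(t)\,x(x-1)(x-t)\]
described in \S\ref{s3}. Its geometric genus is $g=\lfloor m/2\rfloor$.

\begin{Th}\label{T1} If $d$ is very general, the generalised Hodge conjecture holds
for $X_d^N$ for all $N$: a rational sub-Hodge structure of $H^i(X_d^N,\Q)$ with no
component of type $(p,q)$, $p<c$, is supported in codimension $\ge c$.
\end{Th}

See cor.~\ref{c6.1}. The transcendental cohomology of $X_d$ then has Hodge numbers
$(g,m,g)$, and its Hodge group is the whole special orthogonal group. For $m\ge4$
it is not of abelian type (prop.~\ref{p6.1}). We obtain Theorem~\ref{T1} from a
statement modulo rational equivalence:

\begin{Th}\label{T2} Let $d$ be very general, and let $M$ be a direct summand of
the Chow motive $h(X_d^N)$ such that $H^{p,q}(M)=0$ for $p<c$. Then
$M\simeq M'\otimes\bL^c$ with $M'$ effective. In particular $CH_i(M)=0$ for $i<c$.
\end{Th}

See th.~\ref{t6.1} and cor.~\ref{c6.1}.

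The geometric input holds for every $d$. Let $H$ be the part of $h(X_d)$ on which
$y\mapsto-y$ acts by $-1$: it is the Tate-\v Safarevi\v c motive, up to copies of
$\bL$.

\begin{Th}\label{T3} For every $d$ and every $n>g$, the Chow motive $\Lambda^nH$ is
a direct summand of $h(Y_n)\otimes\bL^{n-g}$, where $Y_n$ is either empty or a
smooth projective model of an explicit double cover of $\P^{2g}$.
\end{Th}

See th.~\ref{t5.1}. The branch locus consists of the coordinate hyperplanes and of
four Hankel determinants. The exponent $n-g$ is optimal for
$n\le \operatorname{rk}H-g$. This is the analogue for $X_d$ of the fact that the
symmetric powers of a curve are eventually fibred in projective spaces over its
Jacobian.

The last result concerns the algebra $\End_\gen$ of correspondences at the generic
point.

\begin{Th}\label{T4} If $d$ is very general, the action of $\End_\gen(X_d^N)$ on
$H^{2N,0}(X_d^N)$ has nilpotent kernel. Its image is isomorphic to
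$\prod_\lambda\End_\Q([\lambda])$, where $[\lambda]$ runs through the irreducible
representations of $\fS_N$ whose diagram has at most $g$ rows.
\end{Th}

See th.~\ref{t7.1}.

\medskip

The proof of Theorem~\ref{T3} borrows three ideas.
\begin{itemize}
\item In the construction of automorphic sheaves by Drinfeld and Laumon
\cite{drinfeld,laumon}, a Fourier transform of the symmetric powers of a rank $2$
local system descends to a moduli stack of vector bundles.
\item For a rigid local system, the automorphic sheaf should be the clean extension
of a rank one sheaf \cite{HNY,KY}. We write this rank one sheaf down for the
Legendre family and compare the two sides by a birational map. No theorem from the
Langlands programme is used.
\item An identity between Chow correspondences can be checked in cohomology once it
has been spread over a total space with few cycles. This is Voisin's principle
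\cite{voisin13}.
\end{itemize}
The computation of the top exterior power is a rank $2$ analogue of Schoen's cycles
\cite{schoen}.

Section~\ref{s1} fixes notation, Section~\ref{s2} collects formal properties of
motives of double covers, and Section~\ref{s3} describes the surfaces. In
Section~\ref{s4} we prove the two properties of Hankel determinants on which
everything rests. Theorem~\ref{T3} is proved in Section~\ref{s5}. The other results
are deduced from it in Sections~\ref{s6} and~\ref{s7}.

Let us also say what is not achieved. The conjecture of Bloch, Rovinsky and
Beilinson predicts that the nilpotent ideal in Theorem~\ref{T4} is zero, and we do
not prove this, even for $N=1$. Moreover, the argument uses the rigidity of the
Legendre family, and does not apply to a general elliptic surface.

\section{Notation and conventions}\label{s1}

\subsection{}\label{1.1} The ground field is $\C$ or an extension of $\C$, and
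coefficients are rational. If $T$ is separated of finite type, $\DM(T)$ is the
category of constructible motives over $T$, with its six operations
\cite{ayoub,CD}. We put $\bL=\Q(-1)[-2]$ and write $\int_T$ for the direct image
with compact supports to the ground field. Chow motives, with the contravariant
convention, form a full subcategory of the motives over a field, and
$h(Y)=\int_Y\Q$ for $Y$ smooth and projective. For any $T$,
\begin{equation}\label{eq1.1}
\Hom\Bigl(\int_T\Q,\bL^i\Bigr)=CH_i(T).
\end{equation}
Accordingly, we put $CH_i(M)=\Hom(M,\bL^i)$.

A motive whose stalks all vanish is zero. By base change and localisation, an
integral over $T'\to T$ is therefore unchanged if we \emph{discard} an open or
closed subset of $T$ over which all the fibre integrals vanish.

\subsection{}\label{1.2} The categories $\DM(T)$ carry the Chow weight structure
\cite{hebert,bondarko}; we say \emph{pure} for ``of weight $0$''. The unit is pure
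if $T$ is smooth. Purity is preserved by direct summands and by proper direct
images. The functors $f_!,f^*$ preserve weights $\le0$, and $f_*,f^!$ preserve
weights $\ge0$.

If $M,M'$ are pure and $i$ is a closed immersion, then $\Hom(i^*M,i^!M'[1])=0$. By
localisation and continuity, \emph{if $T$ is integral, every morphism between the
generic fibres of $M$ and $M'$ extends to $T$.}

\subsection{}\label{1.3} A Chow motive with a vanishing exterior power is
finite-dimensional in the sense of Kimura. Finite-dimensional motives are stable
under sums, summands and tensor products. The homologically trivial endomorphisms of
such a motive form a nilpotent ideal (\cite{kimura}, \cite[\S9]{AK}).

\subsection{}\label{1.4} We write $S_n$ for the space of binary forms of degree $n$,
with $S_{-1}=0$, and $\P(S)$ for the space of lines in a vector space $S$. For each
$a\in\P^1$ we choose homogeneous coordinates, hence an evaluation
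$\ev_a\in S_n^\vee$, and a linear form $\ell_a$ vanishing at $a$. When $S_n$ is
identified with the polynomials of degree $\le n$ in $z$, we take $\ell_a=z-a$ and
$\ell_\infty=1$. For a finite set $I$, let $\ell_I=\prod_{a\in I}\ell_a$. Finally,
\[\Pi=\{0,1,\infty\},\qquad F=\ell_\Pi\in S_3.\]

\section{Generalities on double covers}\label{s2}

Let $\sigma$ be a section of the square of a line bundle on $T$, and let
$\pi:T_\sigma\to T$ be the associated double cover. We write $[\sigma]\in\DM(T)$
for the anti-invariant part of $\pi_*\Q$. Its formation commutes with pull-back, it
vanishes on $\{\sigma=0\}$, and $[\sigma\sigma']=[\sigma]\otimes[\sigma']$. If $u$
vanishes nowhere, then $[u^2]=\Q$. By \eqref{eq1.1}, $CH_i(\int_T[\sigma])$ is the
anti-invariant part of $CH_i(T_\sigma)$.

\begin{lemma}\label{l2.1}
a) $\int_{\Gm}[u]=0$, where $u$ is the coordinate.\\
b) If $\xi,\eta$ are independent linear forms on $S$, then
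$\int_{\P(S)}[\xi\eta]=0$.\\
c) $\int_{\P^{2g}}[c_0\cdots c_{2g}(c_0+\dots+c_{2g})]\simeq\bL^g$ for $g\ge1$.
\end{lemma}

\begin{proof} a) The squaring map induces an isomorphism on
$\int_{\Gm}\Q=\bL\oplus\Q[-1]$.

b) The locus $\xi\eta\ne0$ is the product of an affine space and of $\Gm$, with
coordinate $\xi/\eta$. Apply a).

c) The quadric $u_0^2+\dots+u_{2g}^2=v^2$ is a Galois cover of $\P^{2g}$ through
$c_i=u_i^2$. The integral is the part of its motive on which each of the $2g+2$ sign
changes acts by $-1$. These reflections fix the hyperplane class and exchange the two
families of $g$-planes. So this part is the primitive motive $\bL^g$.
\end{proof}

\begin{defn} Let $j$ be the inclusion of $\{\sigma\ne0\}$. We say that $\sigma$ is
\emph{clean} at a point of $\{\sigma=0\}$ if the stalk of $j_*j^*[\sigma]$ vanishes
there, and \emph{clean} if this holds at all such points.
\end{defn}

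Thus $\sigma$ is clean if and only if $[\sigma]=j_!j^*[\sigma]\to j_*j^*[\sigma]$ is
an isomorphism. The condition is local for the smooth topology, and is unchanged if
$\sigma$ is multiplied by a unit. Since $j_*$ commutes with extension of the ground
field, it may be checked at rational points over algebraically closed fields. If $T$
is smooth of dimension $r$ and $\sigma$ is clean, then $[\sigma]$ is pure by
\ref{1.2}, and its Verdier dual is $[\sigma]\otimes\bL^{-r}$.

\begin{lemma}\label{l2.2} Let $\Gm$ act on $T$ with a fixed rational point $t$, and
let $\sigma$ be a semi-invariant function of odd weight. Then $\sigma$ is clean at
$t$. In particular, on a smooth variety, an equation of a reduced divisor with
normal crossings is clean.
\end{lemma}

\begin{proof} Let $a,p:\Gm\times T\to T$ be the action and the projection. Smooth
base change gives $a^*j_*j^*[\sigma]\simeq[u]\otimes p^*j_*j^*[\sigma]$. Restrict
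this to $\Gm\times\{t\}$ and integrate. If $M$ is the stalk at $t$, Lemma
\ref{l2.1} a) gives $M\otimes(\bL\oplus\Q[-1])=0$, so $M=0$. For the last assertion,
scale one coordinate of the local model.
\end{proof}

\section{The surfaces}\label{s3}

Let $\Sigma\subset\P^1$ be the set of roots of $d$, together with $\infty$ if $m$ is
even. Then $|\Sigma|=2g+1$, with $g=\lfloor m/2\rfloor\ge1$. For a binary form $f$,
put $\delta(f)=\prod_{s\in\Sigma}f(s)$. We identify the $t$-line with $\P(S_1)$ by
$t\mapsto\ell_t$. Our surface is then the double cover of $\P^1\times\P(S_1)$
defined by the form $F(x)\ell(x)\delta(\ell)$, of bidegree $(4,2g+2)$.

The branch curve has only nodes and ordinary triple points. Blow up the triple
points, whose exceptional curves join the branch curve, and then all the nodes. We
get a rational surface with a smooth branch curve; $X=X_d$ is its double cover. Let
$H$ be the anti-invariant part of $h(X)$. It satisfies
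$H^\vee\simeq H\otimes\bL^{-2}$, and its complement is a sum of powers of $\bL$.

\begin{lemma}\label{l3.1} We have
\[H\simeq\int_{\P^1\times\P(S_1)}[F(x)\ell(x)\delta(\ell)].\]
The cohomology of $H$ is concentrated in degree $2$. It has $h^{2,0}=g$, and its
rank is
\[b=4g+1-|\Sigma\cap\Pi|.\]
\end{lemma}

\begin{proof} An exceptional curve which is not in the branch curve meets it in two
points, so it contributes $0$ by Lemma \ref{l2.1} a). This gives the formula. The
singularities of the double cover are rational double points, so
$p_g(X)=h^0(\sO(0,g-1))=g$ and $q(X)=h^1(\sO(0,g-1))=0$.

It follows that $b$ is the Euler characteristic of the complement of the branch
curve. Put $a=|\Sigma\cap\Pi|$. Over $\P^1-(\Sigma\cup\Pi)$ the fibres of this
complement have Euler characteristic $-2$, and over $\Pi-\Sigma$ they have Euler
characteristic $-1$. Hence $b=2(2g+2-a)-(3-a)$.
\end{proof}

The generic fibre of $X\to\P^1$ has no constant part. Its Tate-\v Safarevi\v c
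motive \cite[\S8]{kahn} is therefore the transcendental motive $t_2(X)$ of
\cite{KMP}, and $H$ is the sum of this motive and of copies of $\bL$.

\section{Hankel determinants}\label{s4}

\subsection{Definition} Let $n\ge0$ and $\xi\in S_n^\vee$. There are four subsets
$I\subset\Pi$ with $|I|\equiv n\pmod2$; we call them \emph{admissible}. Each point
of $\Pi$ lies in exactly two of them. For $I$ admissible, let $\tau_I(\xi)$ be the
determinant, in the monomial basis, of the bilinear form
\[(p,q)\mapsto\xi(\ell_Ipq)\quad\text{on } S_{(n-|I|)/2}.\]
Put
\[\Theta_n=\prod_{I\text{ admissible}}\tau_I.\]
This is a form of degree $2n+1$ on $S_n^\vee$, and $\Theta_0(\xi)=\xi(1)$.

Suppose that $\xi=\sum_{s\in Z}c_s\ev_s$ for a finite set $Z\subset\P^1$, and let
$w\in S_{n-2r}$. By the Cauchy--Binet formula, the determinant of $\xi(wpq)$ on
$S_r$ is
\begin{equation}\label{eq4.1}
\sum_{Z'\subset Z,\ |Z'|=r+1}\Delta_{Z'}^2\prod_{s\in Z'}c_sw(s),
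\end{equation}
where $\Delta_{Z'}\ne0$ is a Vandermonde determinant.

\subsection{A birational map} If $\ell$ is a linear form, we write
$\ell\xi\in S_{n-1}^\vee$ for $p\mapsto\xi(\ell p)$.

\begin{lemma}\label{l4.1} Let $n\ge1$, and let $\ell$ be a linear form over an
extension of $\C$ which does not vanish at any point of $\Pi$. There is a rational
function $x$ on $S_n^\vee$, homogeneous of degree $0$, such that
$\xi\mapsto(\ell\xi,x)$ is a birational map to $S_{n-1}^\vee\times\P^1$ and
\[\Theta_n(\xi)\,\Theta_{n-1}(\ell\xi)\equiv F(x)\ell(x)\quad\text{modulo squares.}\]
\end{lemma}

\begin{proof} Both sides have odd degree in $\ell$, so we may take $\ell=\ell_t$
with $t\ne0,1,\infty$. Use the affine coordinate $z$, and put
\[D_k(w)=\det\bigl(\xi(wz^{i+j})\bigr)_{0\le i,j<k},\qquad
r=\lceil n/2\rceil,\quad r'=\lfloor n/2\rfloor.\]
For both parities of $n$,
\begin{align*}
\Theta_n(\xi)&=D_{r'+1}(1)\,D_r(\ell_0)\,D_r(\ell_1)\,D_{r'}(\ell_0\ell_1),\\
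\Theta_{n-1}(\ell_t\xi)&=D_r(\ell_t)\,D_{r'}(\ell_0\ell_t)\,
D_{r'}(\ell_1\ell_t)\,D_{r-1}(\ell_0\ell_1\ell_t).
\end{align*}
None of these factors vanishes identically, by \eqref{eq4.1}. Their product is
$P_0P_1P_tP_\infty$, where, for $\{a,a',a''\}=\{0,1,t\}$,
\[P_a=D_r(\ell_a)D_{r'}(\ell_{a'}\ell_{a''}),\qquad
P_\infty=D_{r'+1}(1)D_{r-1}(\ell_0\ell_1\ell_t).\]
We claim that, with a sign $\varepsilon$ depending only on $n$,
\begin{equation}\label{eq4.2}
P_a-P_{a'}=\varepsilon(a'-a)P_\infty.
\end{equation}

Consider the square matrix of size $r+1$ whose rows are indexed by the polynomials
\[\ell_a,\quad\ell_{a'},\quad\ell_a\ell_{a'}z^i\quad(0\le i\le r-2)\]
and whose columns are indexed by the following linear forms on $S_r$:
\[p\mapsto\xi(p),\quad\varphi,\quad p\mapsto\xi(p\ell_{a''}z^j)\quad(0\le j\le r-2).\]
Here $\varphi(p)=\xi(p\ell_{a''}z^{r-1})$ if $n$ is even, and $\varphi(p)$ is the
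coefficient of $z^r$ in $p$ if $n$ is odd. The determinant of this matrix is
$\pm(a-a')D_{r'+1}(1)$. Deleting the first two rows and columns leaves
$D_{r-1}(\ell_0\ell_1\ell_t)$. Deleting the second row and the second column leaves
$D_r(\ell_a)$, while deleting the first row and the first column leaves
$\pm D_{r'}(\ell_{a'}\ell_{a''})$. The other two minors of this kind are obtained by
exchanging $a$ and $a'$, with the same signs. So \eqref{eq4.2} is the
Desnanot--Jacobi identity.

Put $x=\varepsilon P_0/P_\infty$. Then $P_a=\varepsilon(x-a)P_\infty$ for $a=0,1,t$,
and the product is $\pm x(x-1)(x-t)P_\infty^4$. Recall that $-1$ is a square.

The fibres of $\xi\mapsto\ell_t\xi$ are the lines $\xi+u\ev_t$. Along such a line,
the determinants involving $\ell_t$ are constant. The others are affine functions of
$u$, since their matrices vary by a matrix of rank one. Now $x/(x-1)=P_0/P_1$. To
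see that $x$ has degree $1$ on the general line, it is thus enough to find one line
on which $D_r(\ell_0)$ and $D_r(\ell_1)$ are not proportional. Take
$\xi=\ev_{z_1}+\dots+\ev_{z_r}$, with $z_1=0$ and the $z_i$ distinct and different
from $1,t,\infty$. By \eqref{eq4.1}, $D_r(\ell_0)$ is a nonzero multiple of $u$,
whereas $D_r(\ell_1)$ does not vanish at $u=0$.
\end{proof}

Applying the lemma $n$ times and using $\Theta_0(f\xi)=\xi(f)$, we get:

\begin{prop}\label{p4.1} Let $f=\ell^{(1)}\cdots\ell^{(n)}$ be a product of linear
forms as in Lemma \ref{l4.1}. There is a birational map
$\P(S_n^\vee)\dashrightarrow(\P^1)^n$ which identifies the double covers defined by
$\Theta_n(\xi)\xi(f)$ and by $\prod_iF(x_i)\ell^{(i)}(x_i)$.\qed
\end{prop}

\subsection{Cleanness}

\begin{prop}\label{p4.2} The function $\Theta_n$ is clean on $S_n^\vee$.
\end{prop}

\begin{proof} We work over an algebraically closed field. Let $\sB$ be the smooth
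algebraic stack of vector bundles $E$ on $\P^1$, of rank $2$ and degree $-n-2$,
equipped with lines $L_a\subset E_a$ for $a\in\Pi$. An element
$\xi\in S_n^\vee=H^1(\sO(-n-2))$ defines an extension
\[0\to\sO(-n-2)\to E\to\sO\to0.\]
Taking for $L_a$ the fibres of the subbundle, we get a morphism
$\rho:S_n^\vee\to\sB$.

\emph{The morphism $\rho$ is smooth.} Indeed, $[S_n^\vee/\Gm^2]$ is the stack of
points of $\sB$ equipped with a line subbundle of degree $-n-2$ passing through the
three lines $L_a$. The obstructions to deforming such a subbundle along with
$(E,L_\bullet)$ lie in $H^1(\sO(n+2-3))=0$.

\emph{The function $\Theta_n$ comes from $\sB$.} For $I$ admissible, put
\[E_I=\ker\Bigl(E\to\bigoplus_{a\in I}E_a/L_a\Bigr)\otimes\sO\bigl((n+|I|)/2\bigr).\]
This bundle has Euler characteristic $0$. So the line bundle
$\det R\Gamma(E_I)^{-1}$ on $\sB$ has a canonical section, vanishing exactly where
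$H^0(E_I)\ne0$. Let $\theta$ be the product of these four sections; it is a section
of a line bundle $\mathcal D$. At $\rho(\xi)$, the bundle $E_I$ is an extension of
$\sO(r)$ by $\sO(-r-2)$, with $r=(n-|I|)/2$, and the boundary map $S_r\to S_r^\vee$
is the form $\xi(\ell_Ipq)$. Thus $\rho^*\theta=\Theta_n$ in a trivialisation of
$\rho^*\mathcal D$.

\emph{A zero of $\theta$ is decomposable.} By this we mean that $E=N_1\oplus N_2$,
each $L_a$ being a fibre of $N_1$ or of $N_2$. Suppose that $H^0(E_I)\ne0$, so that
$E_I\simeq\sO(e)\oplus\sO(-e-2)$ with $e\ge0$. This bundle carries three lines
$L'_a$: for $a\notin I$ take $L_a$, and for $a\in I$ the kernel of the map from the
fibre of $E_I$ to the twisted fibre of $E$. The complements to $\sO(e)$ form a
torsor under $H^0(\sO(2e+2))$, and this space surjects onto the sum of three fibres.
So there is a complement containing all those $L'_a$ which are not in $\sO(e)$. Hence
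$(E_I,L'_\bullet)$ is decomposable. So is $(E,L_\bullet)$, which is recovered from it
by a twist and by elementary modifications along the $L'_a$, $a\in I$.

At such a point, let $\Gm$ act by scaling $N_1$, and let $J$ be the set of $a$ for
which $L_a$ is a fibre of $N_2$. The weight of $\Gm$ on the fibre of
$\mathcal D^{-1}$ is the sum of the Euler characteristics of the first summands of
the $E_I$, that is,
\[\sum_I\Bigl(\deg N_1+1+\frac{n+|I|}2-|I\cap J|\Bigr)=4(\deg N_1+1)+2n+3-2|J|.\]
This is odd.

Near this point, write $\sB=[Q/GL_k]$ with $Q$ a smooth variety. Then $\Gm$ is a
subgroup of $GL_k$ fixing a point $q\in Q$ above it. On a $\Gm$-stable affine
neighbourhood of $q$, we may trivialise $\mathcal D$ by a semi-invariant section.
Then $\theta$ becomes a semi-invariant function of odd weight, which is clean at $q$
by Lemma \ref{l2.2}. Both projections of $S_n^\vee\times_\sB Q$ are smooth, so
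$\Theta_n$ is clean at the corresponding points.
\end{proof}

\section{Exterior powers}\label{s5}

\subsection{Over a symmetric power of the line} Let $n\ge1$. Choose $s_0\in\Sigma$
and put
\[A=\{\ell\in S_1\mid\ell(s_0)=1\},\qquad B=\{f\in S_n\mid f(s_0)=1\}.\]
The product map $\mu:A^n\to B$ is the quotient by $\fS_n$. Let $V\in\DM(A)$ be the
direct image of $[F(x)\ell(x)]$ from $\P^1\times A$. We compare two motives over $B$:
\[\sV=\mu_*V^{\boxtimes n},\qquad\sW=q_*[\Theta_n(\xi)\xi(f)],\]
where $q:\P(S_n^\vee)\times B\to B$ is the projection. The group $\fS_n$ acts on
$\sV$. Since $\delta$ is multiplicative, Lemma \ref{l3.1} gives an
$\fS_n$-equivariant isomorphism
\begin{equation}\label{eq5.1}
\int_B\sV\otimes[\delta]\simeq H^{\otimes n}.
\end{equation}

Let $K=\C(A^n)$ and $K_0=\C(B)$. Let $E_i/K$ be the elliptic curve
$y^2=F(x)\ell^{(i)}(x)$, where $\ell^{(i)}$ is the $i$-th coordinate of $A^n$. View
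$\mathbf E=E_1\times_K\dots\times_KE_n$ as a $K_0$-variety. The generic fibre
$\sV_\eta$ is the summand $\bigotimes h^1(E_i)$ of $h(\mathbf E)$. Its space of
regular $n$-forms is
\[H^{n,0}(\sV_\eta)=H^0(\mathbf E,\Omega^n).\]
This is a $K$-line with a semilinear action of $\fS_n$. As a $K_0$-vector space, it
is therefore the regular representation.

\begin{lemma}\label{l5.1} a) The motives $\sV$ and $\sW$ are pure.\\
b) The homomorphism $\Q[\fS_n]\to\End(\sV)$ is bijective.
\end{lemma}

\begin{proof} a) The motive $\sV$ is the direct image of $[\sigma]$ under the proper
map $T=(\P^1\times A)^n\to B$, where $\sigma=\prod F(x_i)\ell^{(i)}(x_i)$. The
divisor of $\sigma$ has normal crossings, so $\sigma$ is clean.

For $\sW$, it suffices to see that $\Theta_n(\xi)\xi(f)$ is clean on
$(S_n^\vee-0)\times B$. Where $\xi(f)\ne0$, this follows from Proposition
\ref{p4.2}. Where $\xi(f)=0$, the form $\xi$ is not a multiple of $\ev_{s_0}$, so
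the map $(\xi,f)\mapsto(\xi,u)=(\xi,\xi(f))$ is smooth. And $\Theta_n(\xi)u$ is
clean along $u=0$, by Lemma \ref{l2.2} applied to the scaling of $u$.

b) The map is injective, as the action on $n$-forms shows. Let us show that
$\dim\End(\sV)\le n!$. The Verdier dual of $\sV$ is $\sV\otimes\bL^{-2n}$, so
\[\End(\sV)=CH_{2n}\Bigl(\int_B\sV\otimes\sV\Bigr)
=CH_{2n}\Bigl(\int_{T\times_BT}[\sigma\sigma']\Bigr),\]
where $\sigma,\sigma'$ are the two pull-backs. This is the anti-invariant part of a
Chow group. The set $T\times_BT$ is the union of $n!$ closed subsets isomorphic to
$(\P^1\times\P^1\times A)^n$, and cycles extend from open subsets. So $\End(\sV)$ is
a quotient of the sum of $n!$ copies of $CH_{2n}(R^{\otimes n})$, where
\[R=\int_{\P^1\times\P^1\times\P(S_1)}[F(x)F(x')\ell(x)\ell(x')].\]
Integrate first with respect to $\ell$. By Lemma \ref{l2.1} b), we may discard the
locus $x\ne x'$. Hence $R=\int_U\Q$, where $U$ is the irreducible surface
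$\{F(x)\ell(x)\ne0\}$, and $CH_{2n}(R^{\otimes n})=CH_{2n}(U^n)=\Q$.
\end{proof}

Let $e_+,e_-\in\Q[\fS_n]$ be the symmetriser and the antisymmetriser.

\begin{prop}\label{p5.1} One of $e_+\sV$ and $e_-\sV$ is a direct summand of $\sW$.
\end{prop}

\begin{proof} Let $U'$ be the \'etale double cover of
$\{\Theta_n(\xi)\xi(f)\ne0\}\subset\P(S_n^\vee)_{K_0}$, and let $W$ be a smooth
projective compactification of $U'$. By Proposition \ref{p4.1}, $W_K$ is birational
to the quotient of $\mathbf E$ by the group of even sign changes. The nonzero
$n$-forms on $\mathbf E$ are invariant under this group, so their traces are nonzero
regular forms on $W_K$. Hence $H^0(W,\Omega^n)$ is a $K_0$-line, and it is
anti-invariant on $U'$. The graph of $\mathbf E\dashrightarrow W$ and its transpose
give morphisms of Chow motives over $K_0$
\begin{equation}\label{eq5.2}
\sV_\eta\to h(W)\to\sV_\eta.
\end{equation}
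They induce the trace and the pull-back on $n$-forms, so their composite has rank one
on $H^{n,0}(\sV_\eta)$.

Write $h(U')$ for the ordinary direct image of $\Q$. By cleanness, the composite
\[\sW_\eta=\Bigl(\int_{U'}\Q\Bigr)^-\to h(W)\to h(U')^-\]
is an isomorphism. So $\sW_\eta$ is a direct summand of $h(W)$, with a complement
which maps to zero in $h(U')^-$. A nonzero regular $n$-form on $W$ has a nonzero
class in the de Rham cohomology of $U'$. Therefore the line $H^0(W,\Omega^n)$ belongs
to $\sW_\eta$, and we may replace $h(W)$ by $\sW_\eta$ in \eqref{eq5.2}.

By Lemma \ref{l5.1} a) and \ref{1.2}, these morphisms extend to morphisms
$\sV\to\sW\to\sV$ over $B$. By Lemma \ref{l5.1} b), their composite is an element of
$\Q[\fS_n]$. It has rank one in the regular representation, so it is a nonzero
multiple of $e_+$ or of $e_-$.
\end{proof}

\subsection{Integration} For $c\in\C^\Sigma$, put
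$\xi_c=\sum_{s\in\Sigma}c_s\ev_s\in S_n^\vee$. On $\P(\C^\Sigma)=\P^{2g}$, consider
the following form of even degree, and its integral:
\[\Phi_n(c)=\Theta_n(\xi_c)\prod_{s\in\Sigma}c_s,\qquad
N_n=\int_{\P(\C^\Sigma)}[\Phi_n].\]

\begin{prop}\label{p5.2} We have
$\bL^g\otimes\int_B\sW\otimes[\delta]\simeq\bL^n\otimes N_n$.
\end{prop}

\begin{proof} We compute in two ways the integral of
\[\Bigl[\Theta_n(\xi)\,\xi(f)\,\xi_c(f)\prod_{s\in\Sigma}c_s\Bigr]\]
over the triples $(\xi,f,c)\in\P(S_n^\vee)\times\P(S_n)\times\P(\C^\Sigma)$.

Integrate first with respect to $c$. If $f(s)=0$ for some $s\in\Sigma$, then
$\xi_c(f)$ does not depend on $c_s$. Setting another coordinate equal to $1$, we see
from Lemma \ref{l2.1} a) that the fibre integral vanishes. So we may assume
$\delta(f)\ne0$, and in particular $f\in B$. The substitution $c'_s=c_sf(s)$ turns
$\xi_c(f)\prod c_s$ into $\delta(f)^{-1}(\sum c'_s)\prod c'_s$. By Lemma
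\ref{l2.1} c), we obtain the left hand side.

Now integrate first with respect to $f$. We discard the locus $\xi_c=0$ and then, by
Lemma \ref{l2.1} b), the locus where $\xi$ and $\xi_c$ are independent. There remain
the points $c$ with $\xi_c\ne0$, and $\xi$ is the line spanned by $\xi_c$. The
integrand is then $[\Phi_n(c)\xi_c(f)^2]$. It is the pull-back of $[\Phi_n]$ to the
bundle of affine $n$-spaces $\{\xi_c(f)\ne0\}$, extended by zero. Since $\Phi_n$
vanishes where $\xi_c=0$, we obtain the right hand side.
\end{proof}

Let $Y_n$ be a smooth projective compactification of the \'etale double cover
$Y_n^\circ$ of $\{\Phi_n\ne0\}$. It is empty or of dimension $2g$.

\begin{thm}\label{t5.1} For $n>g$, the motive $\Lambda^nH\otimes\bL^{g-n}$ is a direct
summand of $N_n$, and also of $h(Y_n)$.
\end{thm}

\begin{proof} By \eqref{eq5.1} and Propositions \ref{p5.1} and \ref{p5.2}, the Chow
motive $M=e_\pm H^{\otimes n}\otimes\bL^{g-n}$ is a direct summand of $N_n$, for one
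of the two signs. So it is a direct summand of $\int_{Y_n^\circ}\Q$. The retraction
$\int_{Y_n^\circ}\Q\to M$ is given by a cycle on $Y_n^\circ\times X^n$. Taking its
closure, we see that the retraction factors through $h(Y_n)$. Thus $M$ is a direct
summand of $h(Y_n)$.

It remains to find the sign. As $h^{2,0}(H)=g\ge1$, the motive
$\Sym^nH\otimes\bL^{g-n}$ has a nonzero component of Hodge type $(g+n,g-n)$. Since
$n>g$, it cannot be a summand of $h(Y_n)$. So the sign is $-$.
\end{proof}

\subsection{The top exterior power}

\begin{cor}\label{c5.1} We have $\Lambda^bH\simeq\bL^b$ and $\Lambda^{b+1}H=0$.
\end{cor}

\begin{proof} Note that $b\ge4g-2>g$. Put $\Sigma_0=\Sigma\cap\Pi$. By
\eqref{eq4.1}, $\tau_I(\xi_c)$ is a linear combination, with nonzero coefficients, of
all the squarefree monomials of degree $(n-|I|)/2+1$ in the $c_s$, $s\in\Sigma-I$.
The number of these variables minus this degree is
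\[k_I=\tfrac12\bigl(b-n-1+|I\bigtriangleup\Sigma_0|\bigr),\]
where $\bigtriangleup$ is the symmetric difference.

If $n=b+1$, then $I=\Sigma_0$ is admissible and $k_I=-1$. So $\Phi_n=0$ and $N_n=0$.

If $n=b$, then $I\bigtriangleup\Sigma_0$ runs through the odd subsets of $\Pi$. Thus
$k_I=1$ for $I=\Pi-\Sigma_0$, in which case $\Sigma-I=\Sigma$, and $k_I=0$ for the
three other admissible sets. Therefore
\[\Theta_b(\xi_c)=\Bigl(\prod_I\prod_{s\in\Sigma-I}c_s\Bigr)
\sum_{s\in\Sigma}\frac{\alpha_s}{c_s},\qquad\alpha_s\in\C^*.\]
Each $c_s$ occurs two or four times in the first factor, which is thus a square. The
substitution $c'_s=\alpha_s/c_s$ and Lemma \ref{l2.1} c) give $N_b\simeq\bL^g$. So
$\Lambda^bH$ is a direct summand of $\bL^b$, and its cohomology is not zero.
\end{proof}

\section{The very general twist}\label{s6}

From now on, $d$ is very general among the polynomials of degree $m\ge2$. Then $b=4g$
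if $m$ is even and $b=4g+1$ if $m$ is odd, so the Hodge numbers of $H$ are $(g,m,g)$.
Let $H_B$ be the Betti realisation of $H\otimes\bL^{-1}$. It is a Hodge structure of
weight $0$, equipped with the intersection form.

\subsection{The Hodge group}

\begin{prop}\label{p6.1} The Mumford--Tate group of $H_B$ is $SO(H_B)$. If $g\ge2$,
then $H_B$ is not in the Tannakian category generated by the cohomology of abelian
varieties.
\end{prop}

\begin{proof} The Mumford--Tate group is connected and preserves the form. At a very
general point it contains the identity component of the algebraic monodromy group
\cite[prop.~7.5]{deligne}. So it suffices to show that the Zariski closure $G$ of the
monodromy of the subfamily $d(t)=d_1(t)(t-s)$, with parameter $s$, contains $SO(b)$.

Let $\sG$ be the Legendre local system twisted by $\sqrt{d_1}$. It is irreducible of
rank $2$. Its local monodromy is a transvection at $0$ and $1$, and is $-1$ at the
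roots of $d_1$. By Lemma \ref{l3.1} and the Leray spectral sequence, our local system
on the $s$-line is the middle convolution of $\sG$ with the quadratic character. By
Katz \cite[\S\S2.9, 3.3, 5.1]{katz}, it is irreducible, and at each finite point its
local monodromy modulo invariants is that of $\sG$ modulo invariants, multiplied by
$-1$. So $G\subset O(b)$ is irreducible, and it is generated by two reflections and
by $m-1\ge1$ nontrivial unipotent elements.

We claim that the identity component $G^0$ is irreducible. It is not diagonalisable,
so its simple constituents, which are conjugate under $G$, have dimension $\ge2$. A
reflection in $G$ fixes a hyperplane, which meets every isotypic component of $G^0$;
so it preserves these components. The unipotent elements lie in $G^0$. Hence there is
only one component $U\otimes U'$, with $U$ simple and $G^0$ trivial on $U'$, and every
element of $G$ is a tensor product of two automorphisms. If $\dim U'\ge2$, such a
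product cannot have eigenvalues $(-1,1,\dots,1)$. This proves the claim.

A connected irreducible subgroup of $SL(b)$ normalised by a reflection of determinant
$-1$ is $SL(b)$ or $SO(b)$ \cite[prop.~6.4]{BH}. So $G^0=SO(b)$.

Finally, for a Hodge structure of abelian type, the Lie algebra of the Mumford--Tate
group has only the types $(1,-1)$, $(0,0)$ and $(-1,1)$. If $g\ge2$, then
$\Lambda^2H_B$ has a component of type $(2,-2)$.
\end{proof}

\subsection{Hodge classes} Let $\sC$ be the full subcategory of Chow motives formed by
the direct summands of finite sums of motives $H^{\otimes N}\otimes\bL^j$. It contains
all the $h(X^N)$.

\begin{prop}\label{p6.2} The Hodge realisation is full on $\sC$, and its kernel is
nilpotent in each endomorphism algebra. Consequently, direct sum decompositions and
split injections of realisations lift to $\sC$.
\end{prop}

\begin{proof} Since $H\otimes\bL^{-1}$ is self-dual, fullness means that the
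invariants of $SO(H_B)$ in the tensor powers of $H_B$ are algebraic. By the first
fundamental theorem of invariant theory \cite[ch.~II]{weyl}, they are generated, under
tensor products and permutations, by the quadratic form and by the determinant. The
first is the class of the projector defining $H$. The second is algebraic by Corollary
\ref{c5.1}. The same corollary shows that $H$ is finite-dimensional, so nilpotence
follows from \ref{1.3}. The last assertion holds because idempotents and units lift
modulo a nilpotent ideal.
\end{proof}

\subsection{Coniveau} The \emph{level} of a Hodge structure is the largest value of
$|p-q|$ on its nonzero components. In $\sC$, weights and levels are even.

\begin{thm}\label{t6.1} Every object of $\sC$ is a direct sum of motives with
irreducible realisation. If $M\in\sC$ has an irreducible realisation of weight $2w$
and level $2e$, then $M$ is a direct summand of $h(Y)\otimes\bL^{w-e}$, with $Y$
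smooth and projective of dimension $2e$.
\end{thm}

\begin{proof} The first assertion follows from Proposition \ref{p6.2}. Let $U$ be the
realisation of $M\otimes\bL^{-w}$. It is an irreducible rational representation of
$SO(H_B)$, a group of rank $2g$. Let
$\lambda_1\ge\dots\ge\lambda_{2g-1}\ge|\lambda_{2g}|$ be the highest weight of a simple
constituent $U_0$ of $U_\C$. Let $n_1,\dots,n_k$ be the lengths of the columns of the
diagram $(\lambda_1,\dots,|\lambda_{2g}|)$. Then $U_0$ occurs in
$\bigotimes_j\Lambda^{n_j}H_{B,\C}$ \cite[\S19.5]{FH}. As $U$ is irreducible, it embeds
in $\bigotimes_j\Lambda^{n_j}H_B$. By Proposition \ref{p6.2}, $M\otimes\bL^{-w}$ is a
direct summand of
\[\bigotimes_j\bigl(\Lambda^{n_j}H\otimes\bL^{-n_j}\bigr).\]

Put $e_j=\min(n_j,g)$. The $j$-th factor is a direct summand of
$h(Z_j)\otimes\bL^{-e_j}$ with $\dim Z_j=2e_j$: take $Z_j=X^{n_j}$ if $n_j\le g$, and
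$Z_j=Y_{n_j}$ otherwise (Theorem \ref{t5.1}). Put $Y=\prod Z_j$ and $e'=\sum e_j$. Then
$M$ is a direct summand of $h(Y)\otimes\bL^{w-e'}$, with $\dim Y=2e'$. In particular
$e\le e'$.

On the other hand, the Hodge cocharacter of $H_B$ is conjugate to the dominant
cocharacter $(1,\dots,1,0,\dots,0)$, with $g$ entries equal to $1$. Its largest weight
on $U_0$ is $\lambda_1+\dots+\lambda_g=e'$. So $e\ge e'$.
\end{proof}

\begin{cor}\label{c6.1} Theorems \ref{T1} and \ref{T2} hold.
\end{cor}

\begin{proof} In Theorem \ref{T2} we may assume that the realisation of $M$ is
irreducible. The hypothesis then says that $w-e\ge c$, and we apply Theorem
\ref{t6.1}. For $i<c$, the group $CH_i(M)$ is a direct summand of
$CH_{i-w+e}(Y)=0$.

In Theorem \ref{T1} we may also assume that the sub-Hodge structure is irreducible. By
Proposition \ref{p6.2} it is the realisation of a direct summand $M$ of $h(X^N)$. So it
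is the image of a correspondence $h(Y)\otimes\bL^{w-e}\to h(X^N)$, with $w-e\ge c$. This
correspondence is a cycle of dimension $2N-(w-e)$ on $Y\times X^N$, and its image in
cohomology is supported on the projection of this cycle to $X^N$.
\end{proof}

\begin{rk} The same proof applies to any smooth projective variety whose motive lies in
$\sC$.
\end{rk}

\section{Motives at the generic point}\label{s7}

If $Z$ is smooth, projective and connected of dimension $n$, then $\End_\gen(Z)$ is the
quotient of $CH^n(Z\times Z)$ by the span of the subvarieties which fail to dominate one
of the two factors (\cite{beilinson}, \cite[\S9]{kahn}). It acts on $H^{n,0}(Z)$.

\begin{thm}\label{t7.1} Theorem \ref{T4} holds.
\end{thm}

\begin{proof} Let $T_B$ be the smallest sub-Hodge structure of $H^{2N}(X^N,\Q)$ containing
$H^{2N,0}$. By Proposition \ref{p6.2}, we may write $h(X^N)=T\oplus\bigoplus M_i$, where
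$T$ has realisation $T_B$ and each $M_i$ has an irreducible realisation with no component
of type $(2N,0)$.

Let $2w$ and $2e$ be the weight and the level of $M_i$. Then $w-e\ge1$ or $w+e\le2N-1$. In
the first case, the projector defining $M_i$ factors through $h(Y)\otimes\bL^{w-e}$ by
Theorem \ref{t6.1}, so it is supported over a divisor in one factor. In the second case,
the same holds for its transpose. So $\End_\gen(X^N)$ is a quotient of $\End(T)$.

The algebra $\End(T)$ surjects, with nilpotent kernel, onto the algebra of Hodge
endomorphisms of $T_B$. The latter acts faithfully on $H^{2N,0}$, by the minimality of
$T_B$. This proves the first assertion.

Finally, $T_B(N)_\C$ is the sum of the simple constituents of $H_{B,\C}^{\otimes N}$ whose
highest weight satisfies $\lambda_1+\dots+\lambda_g=N$. These weights are the partitions
$\lambda$ of $N$ with at most $g$ rows. Since $g<b/2$, Weyl's decomposition of traceless
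tensors \cite[\S19.5]{FH} gives
\[T_B(N)=\bigoplus_\lambda U_\lambda\otimes[\lambda],\]
where the $U_\lambda$ are absolutely irreducible and pairwise non-isomorphic
representations of $SO(H_B)$. The second assertion follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{abdulali} S. Abdulali, {\it Tate twists of Hodge structures arising from abelian
varieties}, {\it in} Recent advances in Hodge theory, LMS Lect. Note Ser. {\bf 427},
Cambridge Univ. Press, 2016.
\bibitem{AK} Y. Andr\'e, B. Kahn, {\it Nilpotence, radicaux et structures mono\"\i dales},
Rend. Sem. Mat. Univ. Padova {\bf 108} (2002), 107--291.
\bibitem{ayoub} J. Ayoub, Les six op\'erations de Grothendieck et le formalisme des cycles
\'evanescents dans le monde motivique, Ast\'erisque {\bf 314--315} (2007).
\bibitem{BBU} G. Baldi, G. Binyamini, D. Urbanik, {\it Algebraic Hodge generic points are
dense}, arXiv:2606.08882.
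\bibitem{beilinson} A. Beilinson, {\it Remarks on $n$-motives and correspondences at the
generic point}, {\it in} Motives, polylogarithms and Hodge theory I, Int. Press, 2002, 35--46.
\bibitem{BH} F. Beukers, G. Heckman, {\it Monodromy for the hypergeometric function
${}_nF_{n-1}$}, Invent. Math. {\bf 95} (1989), 325--354.
\bibitem{bondarko} M. Bondarko, {\it Weights for relative motives: relation with mixed
complexes of sheaves}, IMRN {\bf 2014}, 4715--4767.
\bibitem{CD} D.-C. Cisinski, F. D\'eglise, Triangulated categories of mixed motives,
Springer, 2019.
\bibitem{deligne} P. Deligne, {\it La conjecture de Weil pour les surfaces K3}, Invent.
Math. {\bf 15} (1972), 206--226.
\bibitem{drinfeld} V. Drinfeld, {\it Two-dimensional $l$-adic representations of the
fundamental group of a curve over a finite field and automorphic forms on $GL(2)$}, Amer. J.
Math. {\bf 105} (1983), 85--114.
\bibitem{FH} W. Fulton, J. Harris, Representation theory, Springer, 1991.
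\bibitem{groth} A. Grothendieck, {\it Hodge's general conjecture is false for trivial
reasons}, Topology {\bf 8} (1969), 299--303.
\bibitem{hebert} D. H\'ebert, {\it Structure de poids \`a la Bondarko sur les motifs de
Beilinson}, Compos. Math. {\bf 147} (2011), 1447--1462.
\bibitem{HNY} J. Heinloth, B.-C. Ng\^o, Z. Yun, {\it Kloosterman sheaves for reductive
groups}, Ann. of Math. {\bf 177} (2013), 241--310.
\bibitem{kahn} B. Kahn, {\it Motifs et adjoints}, arXiv:1506.08386.
\bibitem{KMP} B. Kahn, J. Murre, C. Pedrini, {\it On the transcendental part of the motive
of a surface}, {\it in} Algebraic cycles and motives 2, LMS Lect. Note Ser. {\bf 344},
Cambridge Univ. Press, 2007, 143--202.
\bibitem{KS} B. Kahn, R. Sujatha, {\it Birational motives, I: pure birational motives},
Ann. $K$-Theory {\bf 1} (2016), 379--440.
\bibitem{KY} M. Kamgarpour, L. Yi, {\it Geometric Langlands for hypergeometric sheaves},
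Trans. Amer. Math. Soc. {\bf 374} (2021).
\bibitem{katz} N. Katz, Rigid local systems, Ann. of Math. Studies {\bf 139}, Princeton
Univ. Press, 1996.
\bibitem{kimura} S.-I. Kimura, {\it Chow groups are finite dimensional, in some sense},
Math. Ann. {\bf 331} (2005), 173--201.
\bibitem{laumon} G. Laumon, {\it Correspondance de Langlands g\'eom\'etrique pour les corps
de fonctions}, Duke Math. J. {\bf 54} (1987), 309--359.
\bibitem{openai} OpenAI, {\it Bloch's conjecture for surfaces with $p_g=0$}, preprint,
2026, \url{https://github.com/openai/math}.
\bibitem{schoen} C. Schoen, {\it Hodge classes on self-products of a variety with an
automorphism}, Compos. Math. {\bf 65} (1988), 3--32.
\bibitem{vial} C. Vial, {\it Generic cycles, Lefschetz representations, and the generalized
Hodge and Bloch conjectures for abelian varieties}, Ann. Sc. Norm. Super. Pisa {\bf 21}
(2020).
\bibitem{voisin96} C. Voisin, {\it Remarks on zero-cycles of self-products of varieties},
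{\it in} Moduli of vector bundles, Dekker, 1996, 265--285.
\bibitem{voisin13} C. Voisin, {\it The generalized Hodge and Bloch conjectures are
equivalent for general complete intersections}, Ann. Sci. \'Ec. Norm. Sup. {\bf 46} (2013),
449--475.
\bibitem{weyl} H. Weyl, The classical groups, Princeton Univ. Press, 1939.
\end{thebibliography}
\end{document}
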